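\documentclass{amsart}
\usepackage{enumitem}
\usepackage{amsmath, amsfonts, amssymb, amsthm, tikz-cd}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\SF}{\mathbb{S}\langle F\rangle}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ei}{\mathbb{E}_\infty}
\newcommand{\T}{\otimes}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oet}{\mathcal{O}_F^{\mathrm{et}}}
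\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\D}{\mathrm{D}}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Idem{Idem}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\tr{tr}
\numberwithin{equation}{section}
\usepackage{hyperref}

\begin{document}

\title{Separable rings in the stable homotopy category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the separable commutative ring objects in the stable homotopy category, with no finiteness or connectivity assumption. They are the finite products of smashing localizations of \'etale extensions of the sphere spectrum. The main new ingredient is that every $\Ei$-ring has the same idempotents as its complex bordism. We also show that separable rings over an arbitrary $\Ei$-ring have finite degree. Finally, we disprove Mathew's purity conjecture for Galois groups, at every prime and every height $n\geq 2$.
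\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A commutative $\Q$-algebra is separable exactly when it is a finite product of number fields. Each number field $F$ spreads out over the integers: removing the ramified primes from $\Spec\OO_F$ leaves an affine scheme $\Spec \Oet$, which is \'etale over~$\Z$. \'Etale $\Z$-algebras lift uniquely to the sphere spectrum $\Sph$, so $F$ determines a ring spectrum $\SF$ with homotopy groups $\Oet\T\pi_*\Sph$.

In this paper, we determine which other ring spectra are \'etale over the sphere in the sense of tensor-triangular geometry. By a \emph{ring} in a tensor-triangulated category we mean a commutative monoid $A$. It is \emph{separable} if the multiplication $A\T A\to A$ splits as a map of bimodules. The simplest examples are the \emph{smashing localizations} of the unit, for which the multiplication is invertible.

Balmer~\cite{bseparability, betale} showed that separable rings can play the role of \'etale maps in tensor-triangular geometry, and Pauwels~\cite{pauwels} developed their Galois theory. To apply this theory to a given category, one needs to know its separable rings. For the unbounded derived category of a Noetherian scheme, the answer is due to Neeman~\cite{neeman}: every separable ring comes from a separated \'etale map followed by a smashing localization. In the stable homotopy category $\SH$, the known results assume finiteness. Rognes~\cite{rognes} proved that $\Sph$ has no nontrivial connected Galois extension, and Mathew~\cite{mathew} computed the Galois group of the $E_n$-local sphere $L_n\Sph$. Naumann and Pol~\cite{np} classified the dualizable separable rings of finite degree over connective ring spectra and in many chromatic examples; see also Ramzi~\cite{ramzi}.

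Our main result (Theorem~\ref{th:classification}) is the analogue of Neeman's theorem for the whole stable homotopy category.

\begin{theorem*}
A ring in $\SH$ is separable if and only if it is a finite product of smashing localizations of rings $\SF$, with $F$ a number field.
\end{theorem*}

Smashing localizations are separable, so they must appear in any such statement. We do not classify them. The theorem says that everything else is arithmetic. For instance, the degree of a separable ring in $\SH$ is the dimension of its rationalization, and the groups of indecomposable quasi-Galois rings in $\SH$ are exactly the finite Galois groups over~$\Q$ (Corollary~\ref{cor:quasigalois}). We also obtain the Galois group of every smashing localization of the sphere, including the finite localization $L_n^f\Sph$ (Corollary~\ref{cor:galoisgroup}).

Over a Noetherian scheme, the residue fields detect all nonzero objects. The residue fields of $\SH$ are the Morava $K$-theories, which do not. They do not even distinguish the separable rings $L_n^f\Sph$ and $L_n\Sph$, which differ for $n\geq 2$ because the telescope conjecture fails~\cite{bhls}. Theorem~\ref{th:idempotents} lets us get around this.

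\begin{theorem*}
For every $\Ei$-ring $R$, the Hurewicz map $\pi_0R\to \MU_0R$ is bijective on idempotents.
\end{theorem*}

Injectivity follows from the nilpotence theorem~\cite{dhs}, so the content is surjectivity. Given an idempotent in $\MU_0R$, we build a perfect $R$-module whose rank jumps exactly where the idempotent vanishes, and we cut out that locus with a Schur functor. The Schur functors in question are those that J.~Smith introduced to construct finite complexes of prescribed type, see~\cite[App.C]{orange} and~\cite{hs}. Burklund, Clausen and Levy have announced a result in a similar spirit, comparing the $T(n)$-local and $K(n)$-local Galois theories. We have not seen a written account of their work and do not use it.

The same Schur functors show that every separable ring over an $\Ei$-ring has finite degree in the sense of~\cite{bdegree}, see Theorem~\ref{th:finitedegree}. Finiteness of the degree is a recurring hypothesis in~\cite{pauwels} and~\cite{np}, and it can fail in other tensor-triangulated categories~\cite{gomez}.

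We conclude by asking whether low heights control Galois theory over other base rings too. Mathew proved this in several cases, and conjectured that $R\to L_1R$ induces an isomorphism on Galois groups for every $L_n$-local $\Ei$-ring~$R$, see~\cite[Conj.10.17]{mathew}. Theorem~\ref{th:purity} disproves this purity conjecture.

\begin{theorem*}
Let $p$ be a prime and $n\geq 2$. There is an $L_n$-local $\Ei$-ring $R$ with $L_{n-1}R\simeq L_{n-1}\Sph$ such that every finite group is the group of an indecomposable faithful Galois extension of $R$ which becomes trivial over $L_{n-1}R$.
\end{theorem*}

\section{Separable Ring Spectra}

\begin{notation}
We write $\T$ for the smash product and $X_\Q$ for the rationalization of a spectrum~$X$. For an $\Ei$-ring $R$, we write $\D(R)$ for the homotopy category of $R$-modules, so that $\SH=\D(\Sph)$. An $R$-module is \emph{free} if it is a sum of shifts of~$R$.

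We write $\Idem(R)$ for the set of idempotents in $\pi_0R$. These correspond to the decompositions of $R$ as a product of two $\Ei$-rings. The functor $\Idem$ is corepresented by $\Sph\times \Sph$, so it takes limits of $\Ei$-rings to limits of sets. We call $R$ \emph{indecomposable} if it has exactly two idempotents.
\end{notation}

\begin{definition}
A \emph{ring in $\D(R)$} is a commutative monoid $(A,\mu,\eta)$ in that category. It is \emph{separable} if $\mu$ has an $A,A$-bilinear section $\sigma:A\to A\T_RA$. It is a \emph{smashing localization of $R$} if $\mu$ is an isomorphism.
\end{definition}

The next result lets us treat separable rings as $\Ei$-rings, which we do from now on.

\begin{theorem}\emph{(\cite[Th.A, B]{ramzi}).}
A separable ring $A$ in $\D(R)$ has an essentially unique structure of $\Ei$-$R$-algebra, and its category of modules in $\D(R)$ is $\D(A)$. For every $\Ei$-$R$-algebra $C$, the space of $\Ei$-$R$-algebra maps $A\to C$ is equivalent to the set of ring morphisms $A\to C$ in $\D(R)$.
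\end{theorem}

\begin{remark}\label{rem:tower}
Separable rings are stable under monoidal functors, finite products, tensor products, ring factors and smashing localizations. If $A$ is separable, an $A$-algebra is separable over $R$ if and only if it is separable over~$A$.

Let $A$ be separable in $\D(R)$. Every ring morphism $A\to R$ is the projection of a decomposition $A\cong R\times A'$, see~\cite[Th.3.1]{pauwels}. In particular, $\mu$ is the projection of a decomposition $A\T_RA\cong A\times A^{[2]}$. Iteration yields Balmer's \emph{splitting tower} of separable rings $R=A^{[0]}\to A=A^{[1]}\to A^{[2]}\to\cdots$. It commutes with extension of scalars, and
\begin{equation}\label{eq:tower}
A^{[m]}\T_RA\cong (A^{[m]})^{\times m}\times A^{[m+1]}
\end{equation}
as $A^{[m]}$-algebras, see~\cite[Prop.3.5]{pauwels}. The \emph{degree} of $A$ is the supremum of all $m$ with $A^{[m]}\neq0$.
\end{remark}

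\begin{example}\label{ex:etale}
Let $O$ be an \'etale $\Z$-algebra, or a filtered colimit of such. By~\cite[\S7.5]{ha}, there is an $\Ei$-ring $\Sph_O$ with $\pi_*\Sph_O=O\T\pi_*\Sph$, and the space of $\Ei$-maps $\Sph_O\to C$ is the set of ring homomorphisms $O\to\pi_0C$. If $O$ is a localization of an \'etale algebra, the diagonal idempotent of $O\T O$ shows that $\Sph_O$ is separable.

For a number field $F$, let $\Oet\subset F$ be the intersection of the local rings of $\OO_F$ at the primes that are unramified over~$\Z$. It is obtained from $\OO_F$ by inverting a generator of a power of the different, so it is \'etale over~$\Z$. We put $\SF:=\Sph_{\Oet}$.
\end{example}

\begin{lemma}\label{lem:field}\emph{(Compare \cite[\S1]{neeman}).}
Let $k$ be a field and $A$ a separable ring in $\D(Hk)$. Then $\pi_*A$ is a finite \'etale $k$-algebra concentrated in degree zero.
\end{lemma}

\begin{proof}
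By the K\"unneth formula, $\pi_*A$ is a separable associative $k$-algebra, hence finite-dimensional and semisimple. A homogeneous element of nonzero degree is therefore nilpotent. It generates a nilpotent ideal by graded commutativity, so it is zero.
\end{proof}

\begin{remark}\label{rem:fracture}
Let $t_1,\ldots,t_h\in\pi_0R$ and let $U\subset\Spec\pi_0R$ be the complement of their common zero locus. For an $\Ei$-$R$-algebra $X$, we write $\widehat X$ for its completion at $(t_1,\ldots,t_h)$. We write $X_U$ for the limit of the rings $X[t_j^{-1}\mid j\in J]$, where $J$ runs over the nonempty subsets of $\{1,\ldots,h\}$. The square
$$\begin{tikzcd}
X\arrow{r}\arrow{d}&\widehat X\arrow{d}\\
X_U\arrow{r}&(\widehat X)_U
\end{tikzcd}$$
is cartesian, see~\cite{gm}. Since $\Idem$ preserves limits, $\Idem(X_U)$ is the set of idempotent sections over $U$ of the quasi-coherent algebra defined by $\pi_0X$.
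\end{remark}

\begin{notation}
Given a prime $p$, we write $K(n)$ for Morava $K$-theory, with $K(0)=H\Q$ and $K(\infty)=H\FF_p$. For $1\leq n<\infty$, the Lubin--Tate spectrum $E_n$ is an $\Ei$-ring with
$$\pi_*E_n=W(\FF_{p^n})[[u_1,\ldots,u_{n-1}]][u^{\pm1}],\qquad |u|=2,\qquad v_i=u_iu^{p^i-1}.$$
We put $\m=(p,u_1,\ldots,u_{n-1})$. The Bousfield localization at $E_n$ is denoted by $L_n$. We write $L_n^f$ for $p$-localization followed by the finite localization away from the finite spectra of type $n+1$. Both functors are smashing.
\end{notation}

We collect the results we need from chromatic homotopy theory.

\begin{theorem}\label{th:chromatic}
Let $C$ be a homotopy associative ring spectrum.
\begin{enumerate}[label=(\alph*)]
\item The kernel of $\pi_*C\to\MU_*C$ consists of nilpotent elements. In particular, $\MU\T C=0$ implies $C=0$, see~\cite[Th.1]{dhs}.
\item If $C$ is $p$-local and $K(n)\T C=0$ for all $0\leq n\leq\infty$, then $C=0$, see~\cite[Th.3]{hs}.
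\item If $C$ is an $L_n$-local $\Ei$-ring with $C_\Q=0$, then $C=0$, see~\cite[Th.2.1]{mnn}.
\item For every spectrum $X$, the totalization of $E_n^{\T(\bullet+1)}\T X$ is $L_nX$, see~\cite[Ch.8]{orange} and~\cite[Th.4.18]{mathew}.
\item The map $\MU\T L_n^f\Sph\to\MU\T L_n\Sph$ is an equivalence. For an $\Ei$-$E_n$-algebra $X$, we have $L_{n-1}X\simeq X_U$ with $U=\Spec(\pi_0E_n)-\{\m\}$, see~\cite[\S6]{gm}.
\end{enumerate}
\end{theorem}

\section{Schur Functors}

We recall Smith's construction and record its effect on modules over an $\Ei$-ring. Fix a prime $p$ and an integer $m\geq1$. Let $\lambda$ be the Young diagram with $m$ rows, of lengths
$$(p-1)m,\ (p-1)(m-1),\ \ldots,\ p-1,$$
and let $k$ be its number of boxes. A box with leg length $\ell$ has arm length $(p-1)\ell+r$ for some $0\leq r\leq p-2$. Its hook length $p\ell+r+1$ is thus prime to~$p$. The Young symmetrizer $c_\lambda\in\Z[\Sigma_k]$ satisfies $c_\lambda^2=hc_\lambda$, where $h$ is the product of the hook lengths. Hence $e_m:=c_\lambda/h$ is an idempotent of $\Z_{(p)}[\Sigma_k]$.

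\begin{definition}
Let $X$ be an object of an idempotent-complete $\Z_{(p)}$-linear symmetric monoidal category. We write $\Phi_m(X)$ for the direct summand of $X^{\T k}$ cut out by~$e_m$.
\end{definition}

Being a functor, $\Phi_m$ preserves retracts. It commutes with additive symmetric monoidal functors, such as extension of scalars.

\begin{lemma}\label{lem:schur}
Let $R$ be a $p$-local $\Ei$-ring and $P$ a finite cell $R$-module with $a$ even cells and $b$ odd cells.
\begin{enumerate}[label=(\alph*)]
\item If $b<(p-1)(m-a)$, then $\Phi_m(P)=0$.
\item If $P$ is free on its cells and $a\geq m$, then $\Phi_m(P)$ is free of positive rank.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $P$ is free on its cells. Then $\pi_*P=V\T\pi_*R$ for a graded free $\Z_{(p)}$-module $V$ of even rank $a$ and odd rank~$b$. We get $\pi_*\Phi_m(P)=e_mV^{\T k}\T\pi_*R$, where $\Sigma_k$ acts with Koszul signs. The $\Z_{(p)}$-module $e_mV^{\T k}$ is free, so its rank can be computed over~$\Q$. By~\cite[Cor.1.9]{deligne}, it vanishes if and only if $\lambda$ has a box in row $a+1$ and column $b+1$. This happens exactly when $b<(p-1)(m-a)$, which proves both statements for free modules.

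For (a) in general, we argue as in~\cite[1.19]{deligne}. The cell structure makes $P$ an object $P_\bullet$ of the homotopy category of filtered $R$-modules, with the Day convolution product. The underlying module and the associated graded are symmetric monoidal functors. So $\Phi_m(P_\bullet)$ is a finite filtration of $\Phi_m(P)$ with associated graded $\Phi_m(\operatorname{gr}P_\bullet)$, which vanishes by the free case.
\end{proof}

\begin{theorem}\label{th:finitedegree}
Let $R$ be an $\Ei$-ring. Every separable ring in $\D(R)$ has finite degree.
\end{theorem}

\begin{proof}
Let $A$ be separable. As a module, $A$ is a filtered colimit of finite cell modules. So $s:=\sigma\eta:R\to A\T_RA$ factors through $P\T_RA$ for some map $P\to A$, where $P$ has finitely many cells, say $a$ even and $b$ odd ones.

Suppose $A$ has infinite degree. Then $\operatorname{colim}_j\pi_0A^{[j]}$ is a nonzero ring, so there is a prime $p$ with $A^{[j]}_{(p)}\neq0$ for all~$j$. Choose $m$ with $b<(p-1)(m-a)$ and put $C:=A^{[m]}_{(p)}$. Let $\varphi_1,\ldots,\varphi_m:C\T_RA\to C$ be the projections given by~\eqref{eq:tower}. We claim that $(\varphi_j\T\varphi_i)s=\delta_{i,j}$. For $i=j$, this holds because $\mu s=1$. For $i\neq j$, take $z\in\pi_0(C\T_RA)$ with $\varphi_j(z)=1$ and $\varphi_i(z)=0$, and apply $\varphi_j\T\varphi_i$ to the identity $(z\T1)s=(1\T z)s$.

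The maps $(1\T\varphi_i)s:C\to C\T_RA$ factor through $C\T_RP$. By the claim, $C^{\oplus m}$ is a retract of $C\T_RP$ in $\D(C)$. Now $\Phi_m(C^{\oplus m})$ is zero by Lemma~\ref{lem:schur}(a) and free of positive rank by Lemma~\ref{lem:schur}(b). This contradicts $C\neq0$.
\end{proof}

\section{Lifting Idempotents}

\begin{lemma}\label{lem:primitive}
Let $R$ be an $\Ei$-ring and $\varepsilon\in\Idem(\MU\T R)$. The two unit maps $\MU\T R\to\MU\T\MU\T R$ agree on~$\varepsilon$.
\end{lemma}

\begin{proof}
Either map exhibits $\pi_*(\MU\T\MU\T R)$ as a polynomial algebra over $\MU_*R$ on even generators. The polynomial degree makes $\pi_0(\MU\T\MU\T R)$ a nonnegatively graded commutative ring, and the idempotents of such a ring lie in degree zero. So both maps are bijective on idempotents. The multiplication of $\MU$ gives a common retraction, so the two bijections coincide.
\end{proof}

\begin{proposition}\label{prop:support}
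Let $R$ be a $p$-local $\Ei$-ring and suppose $\MU\T R\cong T_0\times T_1$ as $\Ei$-rings. There is a perfect $R$-module $N$ such that $T_1\T_RN=0$ and $T_0\T_RN$ is a free $T_0$-module of positive rank.
\end{proposition}

\begin{proof}
Put $T:=\MU\T R$ and $\varepsilon:=(0,1)\in\pi_0T$. Give $\MU$ a cell structure of finite type with even cells only, in which the unit is the bottom cell. There is a finite skeleton $Y\subset \MU$, say with $m\geq1$ cells, such that $\varepsilon$ comes from $\pi_0(Y\T R)$. Choose a preimage and regard it as an $R$-linear map
$$f:R\longrightarrow Y\T R.$$
Let $M$ be the cone of~$f$.

The spectra $Y$, $Y/\Sph$ and $\MU/Y$ have even cells. Hence $T\T Y$ is a free $T$-module on $m$ even generators, one of which is the bottom cell~$\iota$, and $T\T Y\to T\T\MU$ is split injective. By Lemma~\ref{lem:primitive}, the classes $T\T_Rf$ and $\varepsilon\cdot\iota$ in $\pi_0(T\T Y)$ have the same image in $\pi_0(T\T\MU)$. So they are equal.

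It follows that $T_1\T_Rf$ is the inclusion of a basis element, and $T_1\T_RM$ is free on $m-1$ even generators. On the other hand $T_0\T_Rf=0$, and $T_0\T_RM$ is free on $m$ even generators and one odd generator. By Lemma~\ref{lem:schur}, the module $N:=\Phi_m(M)$ has the required properties.
\end{proof}

\begin{theorem}\label{th:idempotents}
For every $\Ei$-ring $R$, the map $\Idem(R)\to\Idem(\MU\T R)$ is bijective.
\end{theorem}

\begin{proof}
The kernel of $\pi_0R\to\MU_0R$ is a nil ideal by Theorem~\ref{th:chromatic}(a), and idempotents lift uniquely modulo a nil ideal of a commutative ring. It is thus enough to show that every idempotent $\varepsilon\in\MU_0R$ lies in the image of $\pi_0R$. This can be checked after localizing at each prime, so we assume $R$ is $p$-local.

Write $\MU\T R=T_0\times T_1$ with $\varepsilon=(0,1)$. Let $N$ be given by Proposition~\ref{prop:support}, and let $N'$ be obtained in the same way with $T_0$ and $T_1$ exchanged. Then $\MU\T N\T_RN'=0$. Since $N\T_RN'$ is perfect, its endomorphism ring spectrum over $R$ is $\MU$-acyclic as well. Theorem~\ref{th:chromatic}(a) gives $N\T_RN'=0$.

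Let $R\to R_N$ be the finite localization away from~$N$. So $R_N\T_RN=0$, and the fibre $\Gamma_N$ of $R\to R_N$ lies in the localizing subcategory generated by~$N$. Define $R_{N'}$ and $\Gamma_{N'}$ likewise. The square of $\Ei$-rings
$$\begin{tikzcd}
R\arrow{r}\arrow{d}&R_N\arrow{d}\\
R_{N'}\arrow{r}&R_N\T_RR_{N'}
\end{tikzcd}$$
is cartesian, because its total fibre $\Gamma_N\T_R\Gamma_{N'}$ vanishes. A shift of $T_0$ is a summand of $T_0\T_RN$, so $T_0\T_RR_N=0$. Similarly $T_1\T_RR_{N'}=0$. The ring $R_N\T_RR_{N'}$ is therefore $\MU$-acyclic, hence zero. We conclude that $R\cong R_N\times R_{N'}$. The image $e\in\MU_0R$ of the idempotent $(1,0)$ satisfies $e(1-\varepsilon)=0=(1-e)\varepsilon$, so $e=\varepsilon$.
\end{proof}

\section{Separable Rings over Lubin--Tate Spectra}

In this section we fix a prime $p$ and $n\geq1$, and write $E:=E_n$ and $E_0:=\pi_0E$. For a prime ideal $\p\subset E_0$ and an $E$-module $X$, we write $X_\p$ for the localization at $\p$ and $\widehat X_\p$ for its completion at~$\p$. The use of residue fields in the next proof follows~\cite{br}, \cite[\S6]{mathew} and~\cite{np}. We allow $p=2$ and do not assume that $A$ is dualizable.

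\begin{lemma}\label{lem:completion}
Let $A$ be a separable ring in $\D(E)$ and $\p\subset E_0$ a prime ideal. Then $\pi_0\widehat A_\p$ is a finite \'etale algebra over the complete regular local ring $\pi_0\widehat E_\p$.
\end{lemma}

\begin{proof}
Put $R:=\widehat E_\p$ and $B:=\widehat A_\p$. We may assume $B\neq0$. Choose a regular system of parameters $t_1,\ldots,t_h$ for $(E_0)_\p$ and let $\kappa:=E_\p/(t_1,\ldots,t_h)$. By~\cite[\S\S3--4]{products}, $\kappa$ has an associative unital product in $\D(E_\p)$. Its homotopy $\kappa_*$ is a graded field and a quotient of $\pi_*E_\p$. So $\kappa_*X:=\pi_*(\kappa\T_EX)$ defines a monoidal functor to graded $\kappa_*$-vector spaces, which need not be symmetric. In particular, $\kappa_*B=\kappa_*A$ is a separable associative $\kappa_*$-algebra. It is free, hence finitely generated by~\cite[Prop.II.2.1]{di}. Let $a$ and $b$ be its even and odd dimensions.

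Write $B_i:=B/(t_1,\ldots,t_i)$ and consider the exact sequences
\begin{equation}\label{eq:koszul}
0\to\pi_j(B_{i-1})/t_i\to\pi_j(B_i)\to\pi_{j-1}(B_{i-1})[t_i]\to0,
\end{equation}
where $[t_i]$ denotes the kernel of~$t_i$. The homotopy groups of the $B_i$ are derived $\p$-complete, so Nakayama's lemma applies to them. Descending induction on $i$ shows that $\pi_*B$ is finitely generated over $\pi_*R$. It thus has a finite free resolution, and $B$ is a finite cell $R$-module. In particular, $B\T_RB$ is already complete and $B$ is a separable ring in $\D(R)$.

We show that $b=0$. Let $d$ be the degree of $B$, which is finite by Theorem~\ref{th:finitedegree}, and put $C:=B^{[d]}$. Then $C\T_RB\cong C^{\times d}$ by~\eqref{eq:tower}. As $C$ is a nonzero perfect $R$-module, $\kappa_*C$ is nonzero and finite-dimensional. Counting dimensions gives $d=a+b$.

Next, consider the trace of the identity of $B$, an element of the domain $\pi_0R$. Extending scalars to the graded fraction field shows that it is the number of even cells of $B$ minus the number of odd cells. Computing this Euler characteristic with $\kappa_*$ instead, we find that the trace is $a-b$. Over $C$, the trace becomes~$d$. Hence $2b=0$ in $\pi_0C$. But $C$ is a nonzero $L_n$-local $\Ei$-ring, so $C_\Q\neq0$ by Theorem~\ref{th:chromatic}(c). Thus $b=0$.

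A second descending induction in~\eqref{eq:koszul} now shows that every $B_i$ has even homotopy, and that $t_1,\ldots,t_h$ is a regular sequence on $\pi_0B$. So $\pi_0B$ is finite free over $\pi_0R$. It is separable by the K\"unneth formula, hence \'etale.
\end{proof}

\begin{proposition}\label{prop:normal}
Let $A$ be a separable ring in $\D(E)$, and let $A_{(0)}$ be its localization at the zero ideal of~$E_0$. Then $\Idem(A)\to\Idem(A_{(0)})$ is bijective.
\end{proposition}

\begin{proof}
Consider the sheaf on $\Spec E_0$ of idempotent sections of $\pi_0A$. Its stalk at $\p$ is $\Idem(A_\p)$. As $\Spec E_0$ is irreducible, the sheaf maps to the constant sheaf with value $\Idem(A_{(0)})$. It suffices to show that $\Idem(A_\p)\to\Idem(A_{(0)})$ is bijective for every $\p$. We use induction on the height $h$ of $\p$, the case $h=0$ being trivial.

Let $h\geq1$ and let $U$ be the punctured spectrum of $(E_0)_\p$. By induction, our sheaf is constant on the irreducible space~$U$. So $\Idem((A_\p)_U)=\Idem(A_{(0)})$ by Remark~\ref{rem:fracture}. By Lemma~\ref{lem:completion}, $\pi_0\widehat A_\p$ is a finite product of regular local rings of dimension~$h$. The preimage of $U$ in the spectrum of each factor is its punctured spectrum, which is nonempty and irreducible. Hence $\Idem(\widehat A_\p)\to\Idem((\widehat A_\p)_U)$ is bijective. The cartesian square of Remark~\ref{rem:fracture} now shows that $\Idem(A_\p)\to\Idem((A_\p)_U)$ is bijective.
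\end{proof}

\section{Separable Rings over the Sphere}

We first compare a separable ring with its rationalization at bounded height.

\begin{proposition}\label{prop:bounded}
Let $A$ be a separable ring in $\SH$. For every prime $p$ and $n\geq1$, the maps
$$\Idem(L_n^fA)\longrightarrow\Idem(L_nA)\longrightarrow\Idem(A_\Q)$$
are bijective.
\end{proposition}

\begin{proof}
The first map is bijective by Theorem~\ref{th:idempotents} and Theorem~\ref{th:chromatic}(e). For the second, write $E:=E_n$. Theorem~\ref{th:chromatic}(d) shows that the rows of
$$\begin{tikzcd}
\Idem(L_nA)\arrow{r}\arrow{d}&\Idem(E\T A)\arrow[yshift=0.6ex]{r}\arrow[yshift=-0.6ex]{r}\arrow{d}&\Idem(E\T E\T A)\arrow{d}\\
\Idem(A_\Q)\arrow{r}&\Idem(E\T A_\Q)\arrow[yshift=0.6ex]{r}\arrow[yshift=-0.6ex]{r}&\Idem(E\T E\T A_\Q)
\end{tikzcd}$$
are equalisers. The separable rings $E\T A$ and $E\T A_\Q$ have the same localization at the zero ideal, so the middle map is bijective by Proposition~\ref{prop:normal}. If two idempotents $e,e'$ of $E\T E\T A$ agree rationally, then $e(1-e')$ and $e'(1-e)$ cut out $L_n$-local $\Ei$-rings with zero rationalization. These vanish by Theorem~\ref{th:chromatic}(c), so $e=e'$. The right-hand map is thus injective, and the left-hand map is bijective.
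\end{proof}

\begin{notation}
Given a prime $p$, let $W:=W(\Fbar)$. We write $\Sph_W$ for the $p$-completion of $\Sph_O$, where $O$ is the strict henselization of $\Z_{(p)}$. The groups $\pi_i\Sph$ are finite for $i>0$, so $\pi_*\Sph_W=W\T\pi_*\Sph$. Hence $\pi_*(\Sph_W\T X)=W\T\pi_*X$ for every spectrum~$X$. In particular, $\Sph_W\T H\FF_p=H\Fbar$.
\end{notation}

The next lemma deals with infinite height.

\begin{lemma}\label{lem:infinite}
Let $A$ be a separable ring in $\SH$ and put $r:=\dim_{\FF_p}\pi_*(H\FF_p\T A)$. Then $r$ is finite, and there is an isomorphism of $\Sph_W$-algebras
$$\Sph_W\T A\cong\Sph_W^{\times r}\times A',$$
where $A'$ is $L_n^f$-local for some $n\geq1$.
\end{lemma}

\begin{proof}
The number $r$ is finite by Lemma~\ref{lem:field}. Let $B$ be a separable ring in $\D(\Sph_W)$ such that $H\FF_p\T B=H\Fbar\T_{\Sph_W}B$ is nonzero. By Lemma~\ref{lem:field} again, there is a map of $\Sph_W$-algebras $B\to H\Fbar$. The multiplication of $B$ is the projection onto a ring factor, so its cotangent complex $\Sigma L_{B/\Sph_W}$ vanishes. Maps out of $B$ therefore lift along square-zero extensions of $\Sph_W$-algebras. Now $HW$ is the limit of the rings $H(W/p^j)$ and $\Sph_W$ is the limit of its Postnikov tower, and both towers consist of square-zero extensions~\cite[\S7.4.1]{ha}. We obtain a ring morphism $B\to\Sph_W$, which splits off a factor $\Sph_W$ by Remark~\ref{rem:tower}.

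Starting from $\Sph_W\T A$ and doing this $r$ times, we get the stated decomposition with $H\FF_p\T A'=0$. By compactness of the sphere, the unit of $H\FF_p$ factors as $\Sph\to Y\to H\FF_p$, with $Y$ finite, in such a way that $\Sph\to Y\T A'$ is zero. Let $k(m)$ denote connective Morava $K$-theory. The connectivity of $k(m)\to H\FF_p$ tends to infinity with $m$, so $Y\to H\FF_p$ lifts to $k(m)$ for large~$m$. The lift preserves the unit, since $\pi_0k(m)=\FF_p$. So there is an $n\geq1$ with $K(m)\T A'=0$ for all $n<m\leq\infty$. If $X$ is a finite spectrum of type $n+1$, then $A'\T\End(X)=0$ by Theorem~\ref{th:chromatic}(b). This means that $A'$ is $L_n^f$-local.
\end{proof}

\begin{lemma}\label{lem:point}
Let $A$ be a separable ring in $\SH$. If the prime $p$ is not invertible in $\pi_0A$, there is a ring homomorphism $\pi_0A\to W$.
\end{lemma}

\begin{proof}
The ring spectrum $A\T\End(\Sph/p)$ is nonzero, $p$-local and rationally trivial. By Theorem~\ref{th:chromatic}(b), we have $K(n)\T A\neq0$ for some $1\leq n\leq\infty$. If $n=\infty$, Lemma~\ref{lem:infinite} gives a ring morphism $A\to\Sph_W$. If $n$ is finite, the completion of $E_n\T A$ at $\m$ is nonzero. By Lemma~\ref{lem:completion}, $\pi_0A$ maps to a nonzero finite \'etale $\pi_0E_n$-algebra. Modulo $u_1,\ldots,u_{n-1}$, this becomes a nonzero finite \'etale $W(\FF_{p^n})$-algebra, which maps to~$W$.
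\end{proof}

\begin{notation}
For an $\Ei$-ring $A$, we write $\Lambda(A)$ for the image of $\pi_0A$ in $\pi_0A_\Q$. If $A$ is separable in $\SH$, then $\pi_0A_\Q$ is a finite product of number fields by Lemma~\ref{lem:field}.
\end{notation}

\begin{corollary}\label{cor:conservative}
Let $A$ be a separable ring in $\SH$. If $A_\Q=0$, then $A=0$. In general, the kernel of $\pi_0A\to\Lambda(A)$ is a nil ideal.
\end{corollary}

\begin{proof}
If $A\neq0$ and $A_\Q=0$, then $\pi_0A$ is a nonzero torsion ring. Some prime $p$ is not invertible in it, and it has no homomorphism to~$W$. This contradicts Lemma~\ref{lem:point}. For the second statement, apply the first to $A[z^{-1}]$, where $z\in\pi_0A$ is torsion.
\end{proof}

\begin{proposition}\label{prop:unramified}
Let $A$ be a separable ring in $\SH$. Then $\Lambda(A)$ is integrally closed in $\pi_0A_\Q$, and $\Lambda(A)/p$ is reduced for every prime~$p$.
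\end{proposition}

\begin{proof}
Fix a prime $p$. It suffices to prove both statements for $\Lambda(A)_{(p)}$. We first reduce to bounded height. Let $r$, $A'$ and $n$ be as in Lemma~\ref{lem:infinite}. As $p$ is not invertible in $L_n^f\Sph$, we have $\Lambda(L_n^f\Sph)=\Z_{(p)}$ and hence $\Lambda(L_n^f\Sph_W)=W$. Therefore
$$W\T\Lambda(A)=W^{\times r}\times\Lambda(A')=W\T\Lambda(L_n^fA)$$
as subrings of $W\T\pi_0A_\Q$. Since $W$ is faithfully flat over $\Z_{(p)}$, we get $\Lambda(A)_{(p)}=\Lambda(L_n^fA)$. So we may assume that $A$ is $L_n^f$-local.

Put $K:=W[p^{-1}]$. The idempotents of $K\T\pi_0A_\Q$ are defined over a number field $F\subset K$. In other words, $F\T\pi_0A_\Q=\prod_iF_i$, where each $K\T_FF_i$ is a field. The ring $O:=F\cap W$ is a discrete valuation ring with uniformizer~$p$. It is the localization of $\OO_F$ at an unramified prime, so $\Sph_O\T A$ is an $L_n^f$-local separable ring. By Proposition~\ref{prop:bounded},
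$$\Sph_O\T A\cong\prod_iA_i\qquad\text{with}\quad\pi_0(A_i)_\Q=F_i.$$
If $p$ is invertible in $\pi_0A_i$, then $\Lambda(A_i)=F_i$. Otherwise, Lemma~\ref{lem:point} gives a homomorphism $\pi_0A_i\to W$. Any two homomorphisms $O\to W$ differ by a power of the Frobenius of $W$, so we may assume it is $O$-linear. It then induces a $K$-algebra map from the field $K\T_FF_i$ to~$K$. This forces $F_i=F$ and $\Lambda(A_i)=O$.

We have shown that $O\T\Lambda(A)$ is a product of fields of characteristic zero and copies of~$O$. So it is integrally closed in its rationalization and reduced modulo~$p$. Both properties descend to $\Lambda(A)$, because $O$ is faithfully flat over $\Z_{(p)}$.
\end{proof}

\begin{theorem}\label{th:classification}\emph{(Classification).}
Every separable ring in $\SH$ is a finite product of indecomposable separable rings. A ring $A$ in $\SH$ is separable and indecomposable if and only if it is a nonzero smashing localization of $\SF$ for some number field~$F$. In that case, $F\cong\pi_0A_\Q$.
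\end{theorem}

\begin{proof}
Let $A$ be separable. By Proposition~\ref{prop:unramified}, $\Lambda(A)$ contains every idempotent of $\pi_0A_\Q$. By Corollary~\ref{cor:conservative}, these lift uniquely to $\pi_0A$. So $A$ is a finite product of indecomposable rings, and $A$ is indecomposable exactly when $\pi_0A_\Q$ is a field.

Suppose $F:=\pi_0A_\Q$ is a field. Proposition~\ref{prop:unramified} shows that $\OO_F\subset\Lambda(A)\subset F$. As $\OO_F$ is a Dedekind domain, $\Lambda(A)$ is an intersection of local rings of $\OO_F$, each of which is a localization of $\Lambda(A)$. These local rings are reduced modulo every prime number, so they are unramified over~$\Z$. Hence $\Oet\subset\Lambda(A)$. Since $\Oet$ is \'etale and $\pi_0A\to\Lambda(A)$ has nil kernel, the inclusion lifts uniquely to $\pi_0A$. By Example~\ref{ex:etale}, we obtain an $\Ei$-map $\SF\to A$, which is a rational equivalence.

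By Remark~\ref{rem:tower}, the multiplication of $A$ is the projection of a decomposition
$$A\T_{\SF}A\cong A\times A',$$
and $A'$ is a separable ring in $\SH$. Rationally, the multiplication is the isomorphism $F\T_FF\to F$. So $A'_\Q=0$, and $A'=0$ by Corollary~\ref{cor:conservative}. This shows that $A$ is a smashing localization of $\SF$.

Conversely, a nonzero smashing localization $A$ of $\SF$ is separable in $\SH$. Its rationalization is a smashing localization of $HF$, and is nonzero by Corollary~\ref{cor:conservative}. So $\pi_0A_\Q=F$ and $A$ is indecomposable.
\end{proof}

\section{Quasi-Galois Theory in the Stable Homotopy Category}

Following~\cite[Def.5.4]{pauwels}, a nonzero ring $A$ is \emph{quasi-Galois} with respect to a finite group $\Gamma$ of automorphisms if the map $A\T A\to\prod_\Gamma A$ with components $\mu(1\T\gamma)$ is invertible. Such a ring is separable. By~\cite[Prop.5.8, Th.5.9]{pauwels}, an indecomposable separable ring $A$ of finite degree is quasi-Galois if and only if it has $\deg(A)$ ring endomorphisms, and these then form the group~$\Gamma$.

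\begin{corollary}\label{cor:quasigalois}
Let $A$ be a separable ring in $\SH$.
\begin{enumerate}[label=(\alph*)]
\item We have $\deg(A)=\dim_\Q\pi_0A_\Q$.
\item Suppose $A$ is indecomposable and put $F:=\pi_0A_\Q$. Then $A$ is quasi-Galois if and only if $F/\Q$ is Galois and every automorphism of $\SF$ extends to~$A$. In that case, its group is $\operatorname{Gal}(F/\Q)$.
\end{enumerate}
In particular, the groups of indecomposable quasi-Galois rings in $\SH$ are exactly the finite Galois groups over~$\Q$.
\end{corollary}

\begin{proof}
Rationalization commutes with the splitting tower and detects the vanishing of its terms by Corollary~\ref{cor:conservative}. This proves~(a). For (b), note that the smashing localization $\SF\to A$ is an epimorphism of $\Ei$-rings. So a ring endomorphism of $A$ is determined by a homomorphism $\Oet\to\pi_0A$, and hence by its effect on~$F$. The ring endomorphisms of $A$ thus correspond to those elements of $\Aut(F)=\Aut(\SF)$ that extend to~$A$. There are $\deg(A)=[F:\Q]$ of them exactly under the stated condition. The condition holds for $A=\SF$ whenever $F/\Q$ is Galois.
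\end{proof}

\begin{remark}\label{rem:galoisgroup}
Let $G$ be a finite group. An $\Ei$-$R$-algebra $A$ with $G$-action is a \emph{$G$-Galois extension} of $R$ if the maps $R\to A^{hG}$ and $A\T_RA\to\prod_GA$ are equivalences~\cite{rognes}. It is \emph{faithful} if $A\T_R-$ is conservative. When $R$ is indecomposable, the faithful $G$-Galois extensions are the $G$-torsors in a Galois category, whose profinite fundamental group $\pi_1^{\mathrm{Gal}}(R)$ is Mathew's \emph{Galois group} of $R$, see~\cite[\S6]{mathew}. They are classified by continuous homomorphisms $\pi_1^{\mathrm{Gal}}(R)\to G$ up to conjugacy, and the indecomposable ones correspond to surjections.
\end{remark}

For $L=L_n\Sph$, the following result is due to Mathew~\cite[\S10]{mathew}.

\begin{corollary}\label{cor:galoisgroup}
Let $L$ be a nonzero smashing localization of $\Sph$. Then $\pi_1^{\mathrm{Gal}}(L)$ is the \'etale fundamental group of the subring $\Lambda(L)\subset\Q$. In particular, $\pi_1^{\mathrm{Gal}}(L_n^f\Sph)\cong\pi_1^{\mathrm{et}}(\Spec\Z_{(p)})$ for all $n\geq1$.
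\end{corollary}

\begin{proof}
The functor $O\mapsto L\T\Sph_O$ sends $G$-Galois extensions of $\Lambda(L)$ to faithful $G$-Galois extensions of~$L$. It is fully faithful by Example~\ref{ex:etale} and Corollary~\ref{cor:conservative}. We show that it is essentially surjective.

Let $A$ be a faithful $G$-Galois extension of~$L$. It is separable in $\SH$, and $\pi_0A_\Q$ is a $G$-Galois algebra over~$\Q$. Let $O$ be the integral closure of $\Lambda(L)$ in $\pi_0A_\Q$, so that $O\subset\Lambda(A)$. If a prime $p$ is not invertible in $\Lambda(L)$, then by faithfulness it is not invertible in $\Lambda(A)$. Proposition~\ref{prop:unramified} shows that some prime of $O$ above $p$ is unramified, and $G$ permutes the primes above $p$ transitively. So $O$ is a $G$-Galois extension of $\Lambda(L)$. The inclusion $O\subset\Lambda(A)$ lifts uniquely to an equivariant map $L\T\Sph_O\to A$. As a map of $G$-torsors, it is an equivalence.
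\end{proof}

\section{A Counterexample to Purity}

The proof of Proposition~\ref{prop:normal} used that a completed separable ring acquires no new idempotents on the punctured spectrum. We now construct a $K(n)$-local $\Ei$-ring that acquires infinitely many, and use them to glue Galois extensions.

Fix a prime $p$ and $n\geq2$. We write $E:=E_n$, $E_0:=\pi_0E$ and $V:=W(\FF_{p^n})$. We view $V$ both as a subring of $E_0$ and as the quotient $E_0/(u_1,\ldots,u_{n-1})$. In this section, \emph{$E$-algebra} means $K(n)$-local $\Ei$-$E$-algebra.

\begin{remark}\label{rem:free}
Let $E\{x\}$ be the free $E$-algebra on a class $x$ of degree zero. We recall its structure, due to Kashiwabara and Strickland, from~\cite[Th.3.2, Prop.5.1, Cor.5.3]{symmetric}. The ring $E^*B\Sigma_k$ is even and finite free over $\pi_*E$, and $\TT_k:=\pi_0L_{K(n)}(E\T B\Sigma_{k+})$ is the $E_0$-linear dual of $E^0B\Sigma_k$. The graded ring $\TT:=\bigoplus_{k\geq0}\TT_k$ is polynomial over $E_0$ on countably many homogeneous elements $t_1,t_2,\ldots$ of positive weight, and $\TT_1=E_0\cdot x$. The ring $E\{x\}$ has even homotopy, and $\pi_0E\{x\}$ is the $\m$-adic completion of~$\TT$. In particular, $\pi_0E\{x\}$ is a domain.

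The total power operation
$$P_k:\pi_0E\{x\}\longrightarrow E\{x\}^0(B\Sigma_k)=\pi_0E\{x\}\T_{E_0}E^0B\Sigma_k$$
is multiplicative, and $P_k(a)$ restricts to $a^k$ on the trivial subgroup. The endomorphism of $E\{x\}$ with $x\mapsto a$ sends $\theta\in\TT_k$ to $\theta(a):=\langle\theta,P_k(a)\rangle$. If $a\in E_0[x]$ is a polynomial of degree $w$, its $k$th extended power lands in weights at most~$kw$. In that case, $P_k(a)\in\TT\T_{E_0}E^0B\Sigma_k$ and $\theta(a)\in\TT$.
\end{remark}

\begin{lemma}\label{lem:phi}
There is an $E_0$-algebra homomorphism $\varphi:\TT\to V$ with $\varphi(x)=p$ and the following property. If $a\in E_0[x]$ satisfies $\varphi(a)=0$, then $\varphi(\theta(ax))=0$ for all $\theta\in\TT_k$ with $k\geq1$.
\end{lemma}

\begin{proof}
Let $\tau_k:=\tr_1^{\Sigma_k}(1)\in E^0B\Sigma_k$ be the transfer of $1$ from the trivial subgroup. Since $p^k/k!\in\Z_{(p)}$, we can define
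$$\varphi(\theta):=\frac{p^k}{k!}\,\langle\theta,\tau_k\rangle\mod(u_1,\ldots,u_{n-1})\qquad\text{for }\theta\in\TT_k.$$
Clearly $\varphi(1)=1$ and $\varphi(x)=p$. The product of $\TT$ is dual to restriction along the inclusions $\Sigma_k\times\Sigma_l\subset\Sigma_{k+l}$. By the double coset formula, $\tau_{k+l}$ restricts to $\binom{k+l}{k}\,\tau_k\times\tau_l$. So $\varphi$ is multiplicative.

For $a\in E_0[x]$, write $\overline P_k(a):=(\varphi\T1)P_k(a)\in V\T_{E_0}E^0B\Sigma_k$. As $\theta(x)=\theta$, the definition of $\varphi$ says that $\overline P_k(x)=(p^k/k!)\,\tau_k$. By Frobenius reciprocity, the product of a class with $\tau_k$ depends only on its restriction to the trivial subgroup. Hence
$$\overline P_k(ax)=\frac{p^k}{k!}\,\overline P_k(a)\,\tau_k=\frac{p^k}{k!}\,\varphi(a)^k\,\tau_k.$$
If $\varphi(a)=0$ and $k\geq1$, this vanishes, and so does $\varphi(\theta(ax))=\langle\theta,\overline P_k(ax)\rangle$.
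\end{proof}

\begin{definition}\label{def:B}
Let $E\{y\}$ be the free $E$-algebra on classes $y_1,\ldots,y_n$ of degree zero. We define $B_1$ as the pushout of $E$-algebras
$$\begin{tikzcd}
E\{y\}\arrow{r}{\rho}\arrow[swap]{d}{y_i\mapsto0}&E\{x\}\arrow{d}\\
E\arrow{r}&B_1,
\end{tikzcd}$$
where $\rho(y_i)=u_ix$ for $1\leq i\leq n-1$ and $\rho(y_n)=(x-p)x$. So $u_ix=0$ and $x^2=px$ in $\pi_0B_1$. Sending $x$ to zero defines an augmentation $B_1\to E$.
\end{definition}

\begin{proposition}\label{prop:nontorsion}
The element $x\in\pi_0B_1$ is not torsion.
\end{proposition}

\begin{proof}
We realize $\varphi$ by an $E\{x\}$-module $N$ and then map $B_1$ to it. Let $z_1,z_2,\ldots$ be the sequence
$$u_1,\ \ldots,\ u_{n-1},\ t_1-\varphi(t_1),\ t_2-\varphi(t_2),\ \ldots,$$
which generates the ideal $\ker\varphi\subset\TT$. Let $N'$ be the colimit of the Koszul modules $E\{x\}/(z_1,\ldots,z_r)$ and put $N:=L_{K(n)}N'$.

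The module $E\{x\}/z_j$ has even homotopy, because $\pi_0E\{x\}$ is a domain. An endomorphism of this module is therefore determined by its value on the unit, so $z_j$ acts as zero on it. As $E\{x\}/z_j$ is a tensor factor of $N'$, every element of $\ker\varphi$ acts as the zero endomorphism of $N$ in $\D(E\{x\})$. The sequence $p,z_1,z_2,\ldots$ is regular on $\pi_*E\{x\}$, so $\pi_*(N'/p)=\FF_{p^n}[u^{\pm1}]$. Moreover, $N'/p$ has $E/\m$ as a tensor factor, so it is $K(n)$-local and agrees with $N/p$. Since $\pi_1(N/p)=0$, the group $\pi_0N$ is torsion-free. The unit class $1\in\pi_0N$ is nonzero modulo~$p$, and so $x\cdot1=p\cdot1$ is not torsion.

Let $s_1,s_2,\ldots$ enumerate the elements $t_j(y_i)$, so that $\pi_0E\{y\}$ is the completion of $E_0[s_1,s_2,\ldots]$. Put $Q_r:=E\{y\}/(s_1,\ldots,s_r)$ and $Q:=\operatorname{colim}_rQ_r$. Suppose $X$ is an $E\{y\}$-module on which every $s_j$ acts as the zero endomorphism. A linear map $g:Q_r\to X$ satisfies $gs_{r+1}=s_{r+1}g=0$, so it extends to $Q_{r+1}$. Hence every linear map $E\{y\}\to X$ extends to~$Q$.

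This applies to $X=E$. The resulting map $Q\to E$ is an equivalence modulo $\m$, because on both sides the homotopy is $\FF_{p^n}[u^{\pm1}]$, generated by the unit. So $L_{K(n)}Q\simeq E$. It also applies to $X=N$, because $\rho(s_j)\in\ker\varphi$ by Lemma~\ref{lem:phi}. Since $N$ is $K(n)$-local, we obtain an $E\{y\}$-linear map $E\to N$ with $1\mapsto1$. By adjunction, this gives an $E\{x\}$-linear map
$$B_1=L_{K(n)}(E\{x\}\T_{E\{y\}}E)\longrightarrow N$$
with $1\mapsto1$. It sends $x$ to $x\cdot1$, which is not torsion.
\end{proof}

We will use the chromatic Nullstellensatz~\cite[Th.D]{bsy}: every nonzero $K(n)$-local $\Ei$-ring admits an $\Ei$-map to a Lubin--Tate spectrum of height $n$ over some algebraically closed field.

\begin{proposition}\label{prop:B}
Let $B$ be the coproduct of countably infinitely many copies of the $E$-algebra~$B_1$.
\begin{enumerate}[label=(\alph*)]
\item The ring $B$ is indecomposable.
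\item For every $r\geq0$, there are nonzero orthogonal idempotents $\delta_0,\ldots,\delta_r$ in $\pi_0L_{n-1}B$ with sum~$1$.
\end{enumerate}
\end{proposition}

\begin{proof}
To prove (a), it suffices to show that an idempotent $e\in\pi_0B$ is zero if it is killed by the augmentation $B\to E$. If $e\neq0$, the Nullstellensatz gives an $\Ei$-map $\psi:B\to E'$ to a Lubin--Tate spectrum of height $n$ with $\psi(e)=1$. Regard $E'$ as an $E$-algebra through~$\psi$. The image of $u_1$ in the domain $\pi_0E'$ is nonzero, because the formal group of $E'$ has height one at the generic point of $\Spec(\pi_0E'/p)$. So every $E$-algebra map $B_1\to E'$ sends $x$ to zero. The space of such maps is a fibre of a map $\Omega^\infty E'\to(\Omega^\infty E')^{\times n}$. Since $\pi_1E'=0$, its components are distinguished by the image of $x$, so it is connected. It follows that $\psi$ factors through the augmentation up to homotopy. This contradicts $\psi(e)=1$.

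For (b), consider the idempotent $x/p$ of $B_1[p^{-1}]$ and the idempotent $0$ of $B_1[u_i^{-1}]$, for $1\leq i\leq n-1$. They agree on overlaps because $u_ix=0$. By Remark~\ref{rem:fracture} and Theorem~\ref{th:chromatic}(e), they define an idempotent $\varepsilon$ of $L_{n-1}B_1$. It is nonzero by Proposition~\ref{prop:nontorsion}, and the augmentation sends it to zero. Let $\varepsilon_j\in\pi_0L_{n-1}B$ be its image under the $j$th inclusion $B_1\to B$, and put
$$\delta_j:=\varepsilon_j\prod_{i<j}(1-\varepsilon_i)\quad\text{for }1\leq j\leq r,\qquad\delta_0:=\prod_{i\leq r}(1-\varepsilon_i).$$
These are orthogonal idempotents with sum~$1$. The augmentation sends $\delta_0$ to~$1$. For $j\geq1$, the map $B\to B_1$ given by the identity on the $j$th copy and by the augmentation on the others sends $\delta_j$ to~$\varepsilon$. So they are all nonzero.
\end{proof}

\begin{theorem}\label{th:purity}
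Let $R:=B\times_{L_{n-1}B}L_{n-1}\Sph$. Then $R$ is an indecomposable $L_n$-local $\Ei$-ring with $L_{n-1}R\simeq L_{n-1}\Sph$. For every finite group $G$, there is an indecomposable faithful $G$-Galois extension of $R$ that becomes trivial over $L_{n-1}R$. In particular, $L_1R$ is indecomposable and the map
$$\pi_1^{\mathrm{Gal}}(L_1R)\longrightarrow\pi_1^{\mathrm{Gal}}(R)$$
is not surjective.
\end{theorem}

\begin{proof}
Applying $L_{n-1}$ and $L_{K(n)}$ to the pullback gives $L_{n-1}R\simeq L_{n-1}\Sph$ and $L_{K(n)}R\simeq B$. The rings $L_{n-1}\Sph$ and $L_1R\simeq L_1\Sph$ are indecomposable by Proposition~\ref{prop:bounded}, and so is $B$ by Proposition~\ref{prop:B}(a). Since $L_{n-1}B\neq0$ and $\Idem$ preserves pullbacks, $R$ is indecomposable.

Let $g_1,\ldots,g_r$ generate $G$, put $g_0:=1$, and choose $\delta_0,\ldots,\delta_r$ as in Proposition~\ref{prop:B}(b). For an $\Ei$-$R$-algebra $X$, let $G$ act on $\prod_GX$ by right translation. Let $\alpha$ be the automorphism of $\prod_GL_{n-1}B$ given by left translation by $g_j$ on the factor cut out by~$\delta_j$. It is a $G$-equivariant map of $L_{n-1}B$-algebras. Define the $\Ei$-$R$-algebra $A$, with its $G$-action, by the pullback
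$$\begin{tikzcd}
A\arrow{rr}\arrow{d}&&\prod_GB\arrow{d}\\
\prod_GL_{n-1}\Sph\arrow{r}&\prod_GL_{n-1}B\arrow{r}{\alpha}&\prod_GL_{n-1}B.
\end{tikzcd}$$
Taking homotopy fixed points recovers the pullback defining $R$, so $A^{hG}\simeq R$. Moreover, $L_{n-1}A$ and $L_{K(n)}A$ are the trivial $G$-Galois extensions of $L_{n-1}R$ and $L_{K(n)}R$. Every $R$-module is $L_n$-local, so the symmetric monoidal functors $L_{n-1}$ and $L_{K(n)}$ are jointly conservative on $R$-modules. It follows that $A\T_RA\to\prod_GA$ is an equivalence and that $A$ is faithful.

An idempotent of $A$ is a compatible pair of idempotents of $\prod_GB$ and $\prod_GL_{n-1}\Sph$, that is, of subsets $I,J\subset G$. As every $\delta_j$ is nonzero, compatibility means that $I=g_jJ$ for all $0\leq j\leq r$. So $I=J$ is stable under left translation by~$G$, and is either empty or all of~$G$. This shows that $A$ is indecomposable.

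By Remark~\ref{rem:galoisgroup}, $A$ defines a surjection $\pi_1^{\mathrm{Gal}}(R)\to G$. It is trivial on the image of $\pi_1^{\mathrm{Gal}}(L_1R)$, because $R\to L_1R$ factors through $L_{n-1}R$. Any $G\neq1$ gives the last statement.
\end{proof}

\end{document}
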